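\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\moy}{\frac1{[k:\Q]}\sum_{\sigma\colon k\hookrightarrow\C}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{theoGR}{Theorem (Gaudron and R\'emond)}
\theoremstyle{definition}
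\newtheorem{rema}[theo]{Remark}

\title{The period theorem with a constant linear in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the period theorem of Masser and W\"ustholz, as formulated by Gaudron and R\'emond, we replace the bound $50g^{2g+6}\max(1,h_F(A),\log\deg_LA)$ by $2g(h_F(A)+2g+2)$. We show that linear growth in the dimension $g$ is necessary, and that the infimum of the numerical coefficients valid in all dimensions is $6/\pi$. The same method bounds the diameter of a polarized abelian variety, optimally up to an absolute factor. For elliptic curves without complex multiplication, the constant $10^7$ of the isogeny theorem becomes $144$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the constant in the period theorem. We determine its order of growth with the dimension, and we remove the logarithmic term which accompanies the height. We then draw some consequences for minimal abelian subvarieties and for isogenies.

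Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $k$, with a polarization $L$. Let $h_F(A)$ be its stable Faltings height, in the original normalization. For each embedding $\sigma\colon k\hookrightarrow\C$, the Riemann form of $L_\sigma$ defines a norm $\|\cdot\|_{L,\sigma}$ on the tangent space $t_{A_\sigma}$, which contains the period lattice $\Omega_{A_\sigma}$. For an abelian subvariety $B\ne A_\sigma$, let $\delta(A_\sigma,L_\sigma,B)$ be the least non-zero distance from a period to $t_B$. The case $B=0$ gives the length $\rho(A_\sigma,L_\sigma)$ of a shortest non-zero period. The supremum over all $B$ is the \emph{essential minimum} $\delta(A_\sigma,L_\sigma)$.

Masser and W\"ustholz \cite{MW} bounded the degree of the smallest abelian subvariety whose tangent space contains a given period. After work of Bost \cite{Bo1} and of David, their theorem was recast in \cite[th\'eor\`eme 1.2]{GR1} as a lower bound for the essential minimum.

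\begin{theoGR} One has
$$\moy\frac{(\deg_LA)^{1/g}}{\delta(A_\sigma,L_\sigma)^2}\le50g^{2g+6}\max(1,h_F(A),\log\deg_LA).$$
\end{theoGR}

To our knowledge, the versions available for arbitrary polarizations, including those behind the isogeny estimates of \cite{GR2}, all have a constant growing faster than exponentially in $g$. They also have a logarithmic term, although the left-hand side is unchanged when $L$ is replaced by a power. Neither feature occurs for principal polarizations, where Autissier's matrix lemma \cite[corollaire 1.4]{Au} gives, for $0<\eps<1$,
$$\frac{(1-\eps)\pi}6\cdot\moy\rho(A_\sigma,L_\sigma)^{-2}\le h_F(A)+\frac g2\log\frac{2\pi^2}\eps.$$
Our starting point is a matrix lemma of similar quality which improves when the degrees grow. Put
$$\beta(A,L)=\max_B\frac{\dim B}{(\deg_LB)^{1/\dim B}},$$
where $B$ runs through the non-zero abelian subvarieties of $A_{\overline k}$, including $A_{\overline k}$ itself.

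\begin{theo}\label{mat} For every polarized abelian variety $(A,L)$ of dimension $g$ over $k$,
$$\moy\rho(A_\sigma,L_\sigma)^{-2}\le2\beta(A,L)\,(h_F(A)+2g+2).$$
\end{theo}

Applied to a suitable quotient of $A$, an inequality of this kind gives our main result.

\begin{theo}\label{per} For every polarized abelian variety $(A,L)$ of dimension $g$ over $k$,
$$\moy\frac{(\deg_LA)^{1/g}}{\delta(A_\sigma,L_\sigma)^2}\le2g\,(h_F(A)+2g+2).$$
More precisely, for $0<\eps<1$ the left-hand side is at most
$$\frac{6g}{\pi(1-\eps)}\Big(h_F(A)+2g+\frac12\log\frac1\eps\Big).$$
\end{theo}

To say in what sense this is optimal, let $c_g$ be the infimum of the numbers $c\ge0$ with the following property: for some $c'$, the left-hand side is at most $c\,h_F(A)+c'$ for all $k$ and all $(A,L)$ of dimension $g$.

\begin{theo}\label{opt} For every $g\ge1$ one has $\dfrac2{\pi e}\,g\le c_g\le\dfrac6\pi\,g$. The upper bound is an equality for $g=1$.
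\end{theo}

Thus $c_g$ has order exactly $g$, and $\sup_gc_g/g=6/\pi$. We do not determine the individual values of $c_g$ for $g\ge2$.

Let us return to the original form of the period theorem. Let $\omega\ne0$ be a period of $A_{\sigma_0}$. Let $A_\omega$ be the smallest abelian subvariety whose tangent space contains $\omega$, and let $k'/k$ be a finite extension over which it is defined.

\begin{theo}\label{mw} With $d=\dim A_\omega$, one has
$$(\deg_LA_\omega)^{1/d}\le2d\,[k':\Q]\,\|\omega\|_{L,\sigma_0}^2\,(h_F(A)+2g+2).$$
\end{theo}

In \cite[th\'eor\`eme 1.3]{GR1} the constant is $195g^{2g+9}$, and the logarithm of $[k':\Q]\|\omega\|^2_{L,\sigma_0}$ appears beside the height.

The method also controls the large periods. Let $\diam(A_\sigma,L_\sigma)$ be the diameter of the flat torus $A_\sigma$, that is, the covering radius of its period lattice.

\begin{theo}\label{dia} With $B$ running through the abelian subvarieties of $A_{\overline k}$ other than $A_{\overline k}$,
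$$\moy\diam(A_\sigma,L_\sigma)^2\le3\,(h_F(A)+5g)\max_B\Big(\frac{\mathrm h^0(A,L)}{\mathrm h^0(B,L)}\Big)^{1/\codim B}.$$
\end{theo}

Powers of elliptic curves show that this is sharp up to an absolute factor, in every dimension and for arbitrarily large heights. Our last statement concerns isogenies.

\begin{theo}\label{iso} Let $E_1,E_2$ be elliptic curves over $k$, without complex multiplication and isogenous over $\overline k$. The least degree $\Delta$ of an isogeny between them satisfies
$$\Delta\le32\,[k:\Q]^2\big(h_F(E_1)+h_F(E_2)+6\big)^2$$
and
$$\Delta\le144\,[k:\Q]^2\Big(h_F(E_1)+\frac12\log[k:\Q]+5\Big)^2.$$
\end{theo}

The general bound of \cite[th\'eor\`eme 1.4]{GR1} is $10^7[k:\Q]^2(\max(h_F(E_1),985)+4\log[k:\Q])^2$.

We now describe the ingredients of the proof and their origins. We take no derivatives and perform no extrapolation. Instead we evaluate sections of a line bundle at the $N$-torsion points of the \emph{dual} variety, and we apply Bost's slope inequality to the determinant of this map. This extends to arbitrary polarizations the argument of Bost and Autissier for principal ones (see \cite{Au} and the appendix of \cite{GR1}). The congruences between torsion points at the primes dividing $N$ are taken into account exactly, through Bost's irreducibility criterion for semistability \cite{Bo1}. This lets $N$ tend to infinity and removes the logarithm of the degree.

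The evaluation map must be injective. We deduce this from an interpolation property on $A$, by a duality which is known algebraically \cite[Theorem A]{AP}. Our analytic proof of it is the Wexler--Raz argument of Gabor analysis (compare \cite{GL}).

The interpolation property is the bound for basepoint-freeness thresholds predicted by Ito, Lozovanu and Caucci. Ito \cite{It} proved it in dimension at most $3$, and Jiang \cite{Ji} proved it in all dimensions up to a factor $2$. Jiang's theorem would give our upper bounds with larger absolute constants. Since the value $6/\pi$ requires the exact form, we include a proof. It keeps the induction on abelian subvarieties of \cite{It,Ji}, and it uses the stability threshold of \cite{FO,BJ}. It borrows from Abban and Zhuang \cite{AZ} the use of bases adapted to two filtrations, and from Zhuang \cite{Zh} the idea of intersecting minimizing centres by means of the summation formula. The passage to a stabilizer is the usual one in zero estimates on algebraic groups.

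\section{Preliminaries}

The averages over $\sigma$ are unchanged by a finite extension of $k$. Until the end of \S\ref{concl} we therefore assume that all abelian subvarieties of $A_{\overline k}$ are defined over $k$, and that all geometric N\'eron--Severi classes of $A$ and of its dual $\widehat A$ have symmetric representatives over $k$.

\subsection{Real polarizations}
A \emph{real} (resp.\ \emph{rational}) \emph{polarization} is an ample class in $\NS(A)\otimes\R$ (resp.\ $\NS(A)\otimes\Q$). Riemann forms, degrees and the invariants above make sense for these classes. We write $L'\le L$ when $L-L'$ is nef, which means $\|\cdot\|_{L',\sigma}\le\|\cdot\|_{L,\sigma}$ for one, hence every, $\sigma$. The function $\beta(A,\cdot)$ is non-increasing and homogeneous of degree $-1$, hence continuous.

Put $\chi(B)=\chi(B,L)=\deg_LB/(\dim B)!$, with $\chi(0)=1$. This is the covolume of $\Omega_{B_\sigma}$. Standard properties of Euclidean lattices therefore show that only finitely many $B$ have $\chi(B)$ below a given bound, and that
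\begin{equation}\label{submod}\chi(B+C)\,\chi((B\cap C)^0)\le\chi(B)\,\chi(C).\end{equation}

Let $f(n)=n^n/n!$, with $f(0)=1$. The ratios $f(n+1)/f(n)$ increase from $1$ to $e$. Hence $\log f$ is convex, and $f(n)^{1/n}$ is increasing and less than $e$. Note that
$$\beta(A,L)=\max_{B\neq0}\big(f(\dim B)/\chi(B)\big)^{1/\dim B}.$$

\subsection{Quotients and duals}\label{quot}
Let $L$ be rational and let $B\ne A$ be an abelian subvariety, with orthogonal complement $B^\perp$. The isogeny $B^\perp\to A/B$ carries $L|_{B^\perp}$ to a rational polarization of $A/B$, again written $L$. Its norms are the quotient norms. Thus, for $C\supset B$,
$$\rho((A/B)_\sigma,L_\sigma)=\delta(A_\sigma,L_\sigma,B_\sigma),\qquad\chi(C/B)=\chi(C)/\chi(B).$$

The dual $L^\vee$ of a real polarization $L$ is the class on $\widehat A$ such that $\varphi_{L^\vee}=\varphi_L^{-1}$. The map $L\mapsto L^\vee$ is an order-reversing homeomorphism between the ample cones. If $A_\sigma=V/\Omega$ has Riemann form $H$ and $E=\operatorname{Im}H$, then $\widehat A_\sigma=V/\Gamma$, where
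$$\Gamma=\{x\in V\ ;\ E(x,\Omega)\subset\Z\},$$
and $L^\vee_\sigma$ has the same Riemann form $H$. The abelian subvarieties of $\widehat A$ are the duals of the quotients $A/B$, and $\chi(\widehat{A/B},L^\vee)=\chi(B)/\chi(A)$.

\subsection{The Faltings height}
Put $h^+(A)=h_F(A)+\frac g2\log(2\pi^2)$ and $\mathsf h(A)=h_F(A)+2g$. Since $\log(2\pi^2)<3$,
\begin{equation}\label{hplus}h^+(A)+\tfrac12\log f(g)\le\mathsf h(A).\end{equation}
The height $h_F$ is additive on products and invariant under duality. An isogeny $\varphi$ changes it by at most $\frac12\log\deg\varphi$. Bost proved that $h^+\ge0$ (see \cite[corollaire 8.4]{GR1}). R\'emond \cite{Re} proved that $h_F(B)+h_F(A/B)\le h_F(A)$ for every abelian subvariety $B$. The last two results give
\begin{equation}\label{hsub}\mathsf h(B)\le\mathsf h(A),\qquad\mathsf h(A/B)\le\mathsf h(A).\end{equation}

\subsection{Theta functions}\label{theta}
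Let $H$ be a positive definite Hermitian form on a complex vector space $V$, linear in the second variable. Put $E=\operatorname{Im}H$ and $|z|^2=H(z,z)$, and let $dz$ be the associated Lebesgue measure. For an entire function $F$ and $w\in V$, put
$$\|F\|(z)=|F(z)|e^{-\pi|z|^2/2},\qquad(U_wF)(z)=F(z-w)\,e^{\pi H(w,z)-\pi|w|^2/2}.$$
Then $\|U_wF\|(z)=\|F\|(z-w)$ and
\begin{equation}\label{weyl}U_wU_{w'}=e^{i\pi E(w,w')}U_{w+w'}=e^{2i\pi E(w,w')}U_{w'}U_w.\end{equation}
If $F(z)=O(e^{c|z|^2})$ with $c<\pi$, the mean value property on spheres centred at $w$ gives
\begin{equation}\label{repro}\int_VF(z)\,e^{\pi H(z,w)-\pi|z|^2}dz=F(w).\end{equation}

Consider a line bundle on a torus $V/\Lambda$ with Appell--Humbert datum $(H,\alpha)$. Its sections are the entire functions $\vartheta$ such that $\alpha(x)U_x\vartheta=\vartheta$ for all $x\in\Lambda$, and $\|\vartheta\|$ is their pointwise cubist norm. We give this space the $L^2$ product for the Haar probability measure, linear in the second variable. By \eqref{weyl}, $U_w$ acts on it unitarily whenever $E(w,\Lambda)\subset\Z$.

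\section{The key theorem}

\subsection{Statement}
All the upper bounds of the introduction come from the following result.

\begin{theo}\label{key} Let $L$ be a real polarization of $A$ and let $0<\eps<1$. Then
\begin{align}
\frac{(1-\eps)\pi}6\cdot\moy\rho(A_\sigma,L_\sigma)^{-2}&\le\beta(A,L)\Big(\mathsf h(A)+\frac12\log\frac1\eps\Big),\label{key1}\\
\frac{(1-\eps)\pi}3\cdot\moy\diam(\widehat A_\sigma,L^\vee_\sigma)^2&\le\beta(A,L)\Big(\mathsf h(A)+g\log\frac1\eps\Big).\label{key2}
\end{align}
\end{theo}

\subsection{First reductions}
We begin by making the polarization as small as the value of $\beta$ allows.

\begin{lemma}\label{shrink} If $\beta(A,L)\le1$, there is a real polarization $L'\le L$ with $\beta(A,L')\le1$ and $\chi(A,L')=f(g)$.
\end{lemma}

\begin{proof} The nef classes $L'\le L$ such that $\chi(B,L')\ge f(\dim B)$ for all $B$ form a non-empty compact set of ample classes. Choose $L'$ in this set with $\chi(A,L')$ minimal. Call $B$ \emph{tight} if $\chi(B,L')=f(\dim B)$. By \eqref{submod} and the convexity of $\log f$, a sum of two tight subvarieties is tight. So there is a largest tight subvariety $C$.

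Suppose that $C\ne A$. The $L'$-orthogonal projector $q$ onto $C$ lies in $\operatorname{End}(A)\otimes\R$. For $0<t<1$ put $L_t=tL'+(1-t)q^*L'$. Then $tL'\le L_t\le L'$, and $L_t$ agrees with $L'$ on $C$. By the finiteness property above, the ratios $\chi(B,L')/f(\dim B)$ for non-tight $B$ are bounded away from $1$. Hence $L_t$ belongs to our compact set when $t$ is close to $1$. But $\chi(A,L_t)=t^{\codim C}\chi(A,L')$, a contradiction.
\end{proof}

Fix a prime $p$ such that $A$ has good reduction at all places above $p$.

\begin{prop}\label{core} Suppose that $\beta(A,L)<1$ and that $L^\vee=2p^{-j}L_0$, where $j\ge0$ and $L_0$ is a symmetric ample line bundle on $\widehat A$. Then the left-hand sides of \eqref{key1} and \eqref{key2} are at most
$$h^+(A)+\frac12\log\chi(A,L)+\frac12\log\frac1\eps\quad\text{and}\quad h^+(A)+\frac12\log\chi(A,L)+g\log\frac1\eps$$
respectively.
\end{prop}

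This proposition implies Theorem~\ref{key}. Indeed, the classes $2p^{-j}L_0$ are dense in the ample cone, so by continuity its conclusion holds for every real polarization with $\beta(A,L)\le1$. By homogeneity we may assume $\beta(A,L)=1$ in the theorem. Replacing $L$ by the class $L'$ of Lemma~\ref{shrink} does not decrease the left-hand sides, and we conclude by \eqref{hplus}.

\subsection{Strategy}
We evaluate the sections of $N^2L^\vee$ on $\widehat A[N]$. Section~\ref{zero} shows that this map is injective. In Section~\ref{proof} we bound its determinant from below in terms of the height, and from above in terms of the period lattices.

\section{Interpolation and a zero lemma}\label{zero}

This section takes place over $\C$. Its first three paragraphs prove the following statement.

\begin{prop}\label{interp} Let $X$ be an abelian variety, $N\ge1$ an integer and $M$ an ample line bundle. Suppose that $\deg_MB>(N^2\dim B)^{\dim B}$ for every non-zero abelian subvariety $B\subset X$. Then the evaluation map $\mathrm H^0(X,M)\to\bigoplus_{x\in X[N]}M_x$ is surjective.
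\end{prop}

\subsection{Valuations and multiplier ideals}
In this paragraph and the next, $X$ has dimension $g\ge2$ and $L$ is very ample on $X$. By a \emph{valuation} we mean $v=\ord_F$, where $F$ is a prime divisor on a smooth projective birational model $\mu\colon X'\to X$. Its centre is $\mu(F)$. Put
$$a(v)=1+\ord_F(K_{X'/X}),\quad S(v)=\frac1{\deg_LX}\int_0^\infty\vol(\mu^*L-tF)\,dt,\quad\kappa=\inf_v\frac{a(v)}{S(v)}.$$
Volumes depend only on numerical classes, so $a$ and $S$ are invariant under translations of $X$. For the blow-up of a point one has $a(v)=g$ and $\vol(\mu^*L-tF)\ge\deg_LX-t^g$. Hence
\begin{equation}\label{kappa}\frac g{g+1}\,\kappa\le\lambda_0:=\frac g{(\deg_LX)^{1/g}}.\end{equation}

A basis $s_1,\dots,s_\ell$ of $\mathrm H^0(X,L^{\otimes m})$ defines a divisor $D=\frac1{m\ell}\sum\operatorname{div}s_i\sim_\Q L$. Let $S_m(v)$ be the maximum of $v(D)$ over all bases. It is attained by every basis adapted to the filtration defined by $v$. We use three facts from \cite[Theorems A and C, Corollary 3.6]{BJ}:
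\begin{itemize}
\item $\kappa>0$;
\item $S_m(v)\to S(v)$ for each $v$;
\item for each $\eta>0$ there is $m_0$ such that $S_m(v)\le(1+\eta)S(v)$ for all $m\ge m_0$ and all $v$.
\end{itemize}
Call an effective $\Q$-divisor $\Delta$ \emph{admissible} if there is $t<1$ such that $u(\Delta)\le t\kappa S(u)$ for all valuations $u$.

\begin{lemma}\label{adm} Let $v$ and $w$ be valuations.
\begin{enumerate}
\item There are admissible divisors $\Delta$ with $v(\Delta)$ and $w(\Delta)$ simultaneously as close as we wish to $\kappa S(v)$ and $\kappa S(w)$.
\item There are admissible divisors $\Delta\equiv cL$ with $c\le\lambda_0$ and with $v(\Delta)$ as close as we wish to $\kappa S(v)$.
\end{enumerate}
\end{lemma}

\begin{proof} Two filtrations of a finite-dimensional space admit a common adapted basis. Let $D$ come from a basis adapted to $v$ and $w$. For (1), take $\Delta=\kappa'D$, with $\kappa'<\kappa$ rational and close to $\kappa$, and then $m$ large.

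For (2), choose a prime divisor $F\in|L|$ not containing the centre of $v$, and take $w=\ord_F$. Then $S(w)=\int_0^1(1-t)^gdt=1/(g+1)$. The divisor $\Delta=\kappa'(D-w(D)F)$ is still admissible, and $v(\Delta)=\kappa'v(D)$. Its class is $\kappa'(1-w(D))L$. By \eqref{kappa}, this coefficient is at most $\lambda_0$ for large $m$.
\end{proof}

Let $\fa\ne0$ be a coherent ideal with zero locus $Z(\fa)$. Let $n(\fa)$ be the least $n\ge1$ such that $\fa\otimes L^{\otimes n}\otimes P$ is globally generated for all $P\in\Pic^0(X)$. For an effective $\Q$-divisor $\Delta$ and a rational $r>0$, the multiplier ideal $\cJ(\Delta,\fa^r)$ consists, at a point $x$, of the germs $\phi$ such that
\begin{equation}\label{mult}v(\phi)>v(\Delta)+rv(\fa)-a(v)\end{equation}
for all $v$ whose centre contains $x$. Its formation commutes with \'etale pull-back. If $\Delta\equiv cL$, Nadel's theorem says that $\cJ(\Delta,\fa^r)\otimes M$ has no higher cohomology when $M-(c+rn(\fa))L$ is ample. For these facts see \cite[Chapter 9]{La}. We also need the following consequence of the summation formula \cite{Tak,JM}:
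\begin{equation}\label{sum}\cJ(\Delta,(\fa+\fb)^{r+s})\subset\cJ(\Delta,\fa^r)+\cJ(\Delta,\fb^s).\end{equation}

For $x\in X$ define
$$\tau_x(\fa)=\inf_v\frac{a(v)-\kappa S(v)}{v(\fa)}\in[0,+\infty],\qquad\tau(\fa)=\inf_x\tau_x(\fa),$$
where $v$ runs through the valuations with $v(\fa)>0$ whose centre contains $x$.

\begin{lemma}\label{tau}
\begin{enumerate}
\item If $\Delta$ is admissible and $x\in Z(\cJ(\Delta,\fa^r))$, then $x\in Z(\fa)$ and $\tau_x(\fa)\le r$.
\item One has $\tau_x(\fa+\fb)\le\tau_x(\fa)+\tau_x(\fb)$.
\end{enumerate}
\end{lemma}

\begin{proof} (1) Some valuation $u$ whose centre contains $x$ satisfies $a(u)\le u(\Delta)+ru(\fa)$. Since $u(\Delta)<\kappa S(u)\le a(u)$, we get $u(\fa)>0$ and $a(u)-\kappa S(u)\le ru(\fa)$.

(2) Let $r>\tau_x(\fa)$ and $s>\tau_x(\fb)$ be rational. Choose $v$ and $w$, with centres containing $x$, such that $a(v)<\kappa S(v)+rv(\fa)$ and $a(w)<\kappa S(w)+sw(\fb)$. Lemma~\ref{adm}(1) gives an admissible $\Delta$ with $a(v)<v(\Delta)+rv(\fa)$ and $a(w)<w(\Delta)+sw(\fb)$. Both ideals on the right of \eqref{sum} then vanish at $x$. So does the ideal on the left, and (1) gives $\tau_x(\fa+\fb)\le r+s$.
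\end{proof}

\subsection{Construction of an abelian subvariety}

\begin{lemma}\label{subvar} Let $0<\eta\le1$. There exist an effective $\Q$-divisor $\Delta\equiv cL$ with $c\le\lambda_0$, an ideal $\fb\ne0$ and a rational $s>0$ with $sn(\fb)\le\eta$, such that some abelian subvariety $B\ne X$ is a connected component of $Z(\cJ(\Delta,\fb^s))$.
\end{lemma}

\begin{proof} For $0\le i<g$, let $\eta_i$ be the infimum of $n(\fa)\tau(\fa)$ over the ideals $\fa\ne\cO_X$ with $\dim Z(\fa)\le i$. Put $\eta_{-1}=+\infty$.

We first check that $\eta_{g-1}=0$. Given $t>0$, choose $v$ with $a(v)<(\kappa+t)S(v)$. For large $m$ there is $D\in|mL|$ with $v(D)\ge mS(v)/2$. The ideal $\fa=\cO_X(-D)$ then has $n(\fa)\le m+1$ and $\tau(\fa)\le2t/m$, so $\eta_{g-1}\le4t$.

Let $d$ be the least integer with $\eta_d=0$. Fix integers $n_0>\lambda_0+g+1$ and $K>1$ such that $n_0/(K-1)<\eta_{d-1}$.

\smallskip
\noindent\textbf{Claim.} \emph{Let $\dim Z(\fa)\le d$, and let $r$ be rational with $K\tau(\fa)<r\le1/n(\fa)$. Then there is an admissible $\Delta\equiv cL$ with $c\le\lambda_0$ such that $Z(\cJ(\Delta,\fa^r))$ has dimension $d$.}
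\smallskip

Indeed, choose $v$ with $a(v)-\kappa S(v)<rv(\fa)/K$. By Lemma~\ref{adm}(2), choose $\Delta$ with $a(v)-v(\Delta)<rv(\fa)/K$. Put $\cJ=\cJ(\Delta,\fa^r)$. By \eqref{mult} we have $v(\cJ)>(K-1)rv(\fa)/K>0$, whence $\tau(\cJ)\le1/(K-1)$. Nadel's theorem and Castelnuovo--Mumford regularity give $n(\cJ)\le n_0$. Thus $n(\cJ)\tau(\cJ)<\eta_{d-1}$, which forces $\dim Z(\cJ)\ge d$. Since $Z(\cJ)\subset Z(\fa)$ by Lemma~\ref{tau}(1), the claim follows.

As $\eta_d=0$, we can choose $\fa$ and $r$ as in the claim such that $s=(g+2)Kr$ satisfies $sn(\fa)\le\eta$. The claim and Lemma~\ref{tau}(1) provide an irreducible component $Y$ of $Z(\fa)$, of dimension $d$, such that $\tau_y(\fa)\le r$ for all $y\in Y$. Let $B$ be the identity component of the stabilizer of $Y$, so that $\dim B\le d<g$. Consider
$$W=\{x\in X\ ;\ x+Y\subset Z(\fa)\}=\bigcap_{y\in Y}(Z(\fa)-y).$$
For $x\in W$, the set $x+Y$ is one of the finitely many components of $Z(\fa)$. Hence $W$ is a finite union of cosets of $B$.

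If $T$ is an irreducible closed set not contained in $W$, then $T\not\subset Z(\fa)-y$ for general $y\in Y$. Choosing points successively, and lowering the dimension outside $W$ at each step, we find $y_0,\dots,y_g\in Y$ with $W=\bigcap_i(Z(\fa)-y_i)$. Let $\fb$ be the sum of the pull-backs of $\fa$ by the translations $x\mapsto x+y_i$. Then $Z(\fb)=W$ and $n(\fb)\le n(\fa)$. By translation invariance and Lemma~\ref{tau}(2),
$$\tau(\fb)\le\tau_0(\fb)\le\sum_{i=0}^g\tau_{y_i}(\fa)\le(g+1)r<s/K.$$
So the claim applies to $(\fb,s)$. It gives $\Delta$ such that $Z(\cJ(\Delta,\fb^s))$ is a closed subset of $W$ of dimension $d\ge\dim B$. This subset must have a coset of $B$ as a connected component. Translating $\Delta$ and $\fb$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{interp}}
We argue by induction on $g=\dim X$. The case $g=0$ is trivial, and the case $g=1$ follows from Riemann--Roch.

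For $g\ge2$, let $L$ be a very ample power of $M$ and write $M\equiv N^2\lambda L$. The hypothesis for $B=X$ says that $\lambda>\lambda_0$. Apply Lemma~\ref{subvar} with $\eta<\lambda-\lambda_0$, and put $\cJ=\cJ(\Delta,\fb^s)$. Since $[N]^*L\equiv N^2L$, Nadel's theorem applied after pull-back gives $\mathrm H^1(X,[N]^*\cJ\otimes M)=0$. Let $\Sigma$ be the open and closed part, supported on $[N]^{-1}B$, of the subscheme defined by $[N]^*\cJ$. Every section of $M$ on $\Sigma$ then extends to $X$.

The set $[N]^{-1}B$ is a disjoint union of cosets $x+B$ with $x\in X[N]$, and $(x+B)\cap X[N]=x+B[N]$. By induction, any prescribed values on $X[N]$ are taken by a section of $M$ on $[N]^{-1}B$. The conormal bundle of $x+B$ is trivial and $\mathrm H^1(x+B,M)=0$. So this section lifts to every infinitesimal neighbourhood of $[N]^{-1}B$, hence to $\Sigma$, and hence to $X$.\qed

\subsection{The zero lemma}
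We use the notation of \S\S\ref{quot} and \ref{theta}.

\begin{prop}\label{zerolemma} Let $L$ be a rational polarization of $V/\Omega$ with Riemann form $H$, such that $\beta(V/\Omega,L)<1$. Let $F$ be an entire function on $V$ with $\|F\|$ bounded. If $F$ vanishes on $\Gamma$, then $F=0$.
\end{prop}

\begin{proof} Choose a rational $t$ with $\beta(V/\Omega,L)<t<1$, and an integer $n\geq1$ such that $n^2tL$ is integral. Identify $V/n\Omega$ with $V/\Omega$ by $z\mapsto z/n$. Proposition~\ref{interp} shows that, for each Appell--Humbert datum $(tH,\alpha)$ on $V/n\Omega$, there is a theta function equal to $1$ at $0$ and to $0$ on $\Omega\setminus n\Omega$. Let $\vartheta_\alpha$ be the one of least $L^2$ norm.

The semicharacters $\alpha$ form a torsor under the compact group $\Hom(n\Omega,\mathrm U(1))$. The corresponding spaces of theta functions are obtained from one another by translation, so they form a continuous Hermitian vector bundle over this torsor. Evaluation is surjective on every fibre, so $\vartheta_\alpha$ depends continuously on $\alpha$. Put $\gamma=\int\vartheta_\alpha\,d\alpha$, for the invariant probability measure. For $\omega\in n\Omega\setminus\{0\}$, the value $\vartheta_\alpha(\omega)=\alpha(\omega)e^{\pi t|\omega|^2/2}$ has mean zero. Thus $\gamma$ is entire and
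$$\gamma(0)=1,\qquad\gamma|_{\Omega\setminus\{0\}}=0,\qquad\gamma(z)=O(e^{\pi t|z|^2/2}).$$

Fix $b\in V$ and put $\Phi(z)=(U_bF)(z)\gamma(z)e^{-\pi|z|^2}$. This function has Gaussian decay because $t<1$. We have $2iE(z,w)=H(z,w)-H(w,z)$, so \eqref{repro} gives
$$\int_V\Phi(z)e^{2i\pi E(z,w)}dz=\Phi(w).$$
Poisson's formula therefore reads
$$\vol(V/\Gamma)\sum_{x\in\Gamma}\Phi(x+b)=\sum_{\omega\in\Omega}\Phi(\omega)e^{-2i\pi E(b,\omega)}.$$
The left-hand side is $0$, and the right-hand side is $(U_bF)(0)$. Hence $F(-b)=0$.
\end{proof}

\section{Proof of the key theorem}\label{proof}

Until the end of \S\ref{concl} we work under the hypotheses of Proposition~\ref{core}.

\subsection{Choice of parameters and metrics}
Put $X=\widehat A$. Let $N\ge p^j$ be a power of $p$, which will tend to infinity. Rigidify $L_0$ at the origin, and put $M=L_0^{\otimes m}$ with $m=2N^2p^{-j}$. Then $2N$ divides $m$, the class of $M$ is $N^2L^\vee$, and
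$$\nu:=\mathrm h^0(X,M)=N^{2g}/\chi(A,L).$$

Choose a finite extension $K$ of $k$, containing the $N$-th roots of unity, over which $(X,M,X[N])$ has a Moret-Bailly model \cite[\S4.3]{Bo2}. This consists of a semi-abelian model $\mathcal X$ over $\cO_K$, to which all $N$-torsion points extend, and a cubist Hermitian extension $\mathcal M$ of $M$. At every place it induces the canonical norm on the fibres of $M$ at these points. By \cite[Theorem 4.10(v)]{Bo2}, the module $\mathcal E=\mathrm H^0(\mathcal X,\mathcal M)$, with its $L^2$ norms, has normalized slope
\begin{equation}\label{slope}\widehat\mu(\overline{\mathcal E})=-\frac12h^+(A)+\frac14\log\nu.\end{equation}

There is an isomorphism of rigidified line bundles
$$L_0^{\otimes2N}\simeq[N+1]^*L_0\otimes[N]^*L_0^{-1}\otimes L_0^{-1},$$
and it is an isometry for the canonical norms at all places. On $X[N]$ we have $[N+1]=\mathrm{id}$ and $[N]=0$. We thus obtain a trivialization of $L_0^{\otimes 2N}$, and hence of $M$, on $X[N]$, which has norm $1$ everywhere. At a place $v\mid p$ the model $\mathcal X_v$ is an abelian scheme and the isomorphism extends to it. The trivialization then extends to the finite flat group scheme $\mathcal X_v[N]$. In this way sections of $M$ define functions on $X[N]$.

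\subsection{The bundle of functions on torsion points}
Let $\mathcal R$ be the $\cO_K$-module of functions $\phi\colon X[N](K)\to\cO_K$ which belong to $\cO(\mathcal X_v[N])$ for every $v\mid p$. At the infinite places we give it the norm $(N^{-2g}\sum_x|\phi(x)|^2)^{1/2}$. By the previous paragraph, evaluation defines an $\cO_K$-linear map $\mathcal E\to\mathcal R$.

\begin{lemma}\label{semist} The Hermitian bundle $\overline{\mathcal R}$ is semistable of slope $\frac g2\log N$.
\end{lemma}

\begin{proof} The module of all $\cO_K$-valued functions, with the same norms, has slope $g\log N$. Its discriminant as an algebra is $1$. The discriminant of $\cO(\mathcal X_v[N])$ is generated by $N^{gN^{2g}}$ \cite[Proposition 2]{Ta}. Passing to the submodule $\mathcal R$, of rank $N^{2g}$, therefore lowers the slope by $\frac g2\log N$.

Translations by points of $X[N](K)$ are isometric automorphisms of $\overline{\mathcal R}$. So are multiplications by characters of $X[N](K)$. Indeed, a character is a generic point of the Cartier dual of $\mathcal X_v[N]$. This dual is finite, so the point is integral and the character is a unit of $\cO(\mathcal X_v[N])$.

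These operators act irreducibly on $\mathcal R\otimes K$: a subspace stable under the characters is spanned by indicator functions of points, and translations permute those transitively. The maximal destabilizing subspace is stable under all isometric automorphisms, so it is the whole space.
\end{proof}

For $\sigma\colon k\hookrightarrow\C$, let $G_\sigma$ be the Hermitian operator on $\mathrm H^0(X_\sigma,M_\sigma)$ defined by
$$\langle s,G_\sigma s\rangle=N^{-2g}\sum_{x\in X_\sigma[N]}\|s(x)\|^2.$$
Write $A_\sigma=V/\Omega$, and identify $V/N\Gamma$ with $X_\sigma=V/\Gamma$ by $z\mapsto z/N$. Then $M_\sigma$ has a datum $(H,\alpha)$, where $H$ is the Riemann form of $L_\sigma$, and $X_\sigma[N]$ becomes $\Gamma/N\Gamma$. By Proposition~\ref{zerolemma}, the map $\mathcal E\to\mathcal R$ is injective and $G_\sigma$ is positive definite.

The image of $\mathcal E$, with the norms induced by $\overline{\mathcal R}$, has slope equal to $\widehat\mu(\overline{\mathcal E})$ minus the average of $\frac1{2\nu}\log\det G_\sigma$. By Lemma~\ref{semist} this slope is at most $\frac g2\log N$. When we insert \eqref{slope}, the terms in $\log N$ cancel and we get
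\begin{equation}\label{lower}\moy\frac1\nu\log\det G_\sigma\ge-h^+(A)-\frac12\log\chi(A,L).\end{equation}

\subsection{Archimedean estimates}

\begin{lemma}\label{upper} Fix $\sigma$ and put $\rho=\rho(A_\sigma,L_\sigma)$. Then $D_\sigma=\limsup_{N\to\infty}\frac1\nu\log\det G_\sigma$ satisfies
$$D_\sigma\le-\frac{(1-\eps)\pi}{6\rho^2}+\frac12\log\frac1\eps,\qquad D_\sigma\le-\frac{(1-\eps)\pi}3\diam(\widehat A_\sigma,L^\vee_\sigma)^2+g\log\frac1\eps.$$
\end{lemma}

\begin{proof} The operators $U_w$ with $w\in N^{-1}\Omega$ act unitarily on our space of theta functions. The lattice $N^{-1}\Omega$ contains $\Gamma$, because $NL^\vee$ is integral. Consider the theta function
$$\theta_N=\sum_{x\in N\Gamma}\alpha(x)U_x1.$$
It tends to $1$ locally uniformly on $V$ as $N\to\infty$. Since $\vol(V/N\Gamma)=\nu$, unfolding the integral and using \eqref{repro} gives $\nu\langle\theta_N,\vartheta\rangle=\vartheta(0)$ for every theta function $\vartheta$. It follows that $\|\vartheta\|(x)=\nu|\langle U_x\theta_N,\vartheta\rangle|$ for $x\in\Gamma$.

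Let $T$ be a positive definite operator commuting with the $U_x$ for $x\in\Gamma$. The last formula gives $\tr(G_\sigma T)=\nu^2\langle\theta_N,T\theta_N\rangle$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}\frac1\nu\log\det G_\sigma\le\log\big(\nu\langle\theta_N,T\theta_N\rangle\big)-\frac1\nu\log\det T.\end{equation}
We make two choices of $T$.

\emph{First choice.} Let $\omega\in\Omega$ have norm $\rho$. Let $\phi(t)=\sum a_ne^{2i\pi nt}$ be a strictly positive trigonometric polynomial, and put $T=\sum a_nU_\omega^n=\sum a_nU_{n\omega}$. This operator is positive definite, and by \eqref{weyl} it commutes with the $U_x$ for $x\in\Gamma$.

Fix $n\ne0$. For large $N$ we have $n\omega\notin N\Gamma$, so some $w\in N^{-1}\Omega$ has $E(w,n\omega)\notin\Z$. Conjugation by $U_w$ multiplies $U_{n\omega}$ by a scalar different from $1$, so $\tr U_\omega^n=0$. By Weyl's criterion the eigenvalues of $U_\omega$ become equidistributed on the circle, and $\frac1\nu\log\det T\to\int_0^1\log\phi$. On the other hand
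$$\nu\langle\theta_N,T\theta_N\rangle=(T\theta_N)(0)\longrightarrow\sum_na_ne^{-\pi n^2\rho^2/2}=\frac{\sqrt2}\rho\int_\R\phi(t)e^{-2\pi t^2/\rho^2}dt.$$
Hence
$$D_\sigma\le\log\Big(\frac{\sqrt2}\rho\int_\R\phi(t)e^{-2\pi t^2/\rho^2}dt\Big)-\int_0^1\log\phi.$$
By uniform approximation this holds for every strictly positive continuous $\phi$ of period $1$. Take $\phi(t)=\exp(2\pi(1-\eps)\dist(t,\Z)^2/\rho^2)$. Since $\dist(t,\Z)\le|t|$, the first term is at most $\frac12\log\frac1\eps$. The last integral equals $(1-\eps)\pi/(6\rho^2)$.

\emph{Second choice.} Let $\phi(z)=\exp(\pi(1-\eps)\dist(z,\Gamma)^2)$. Define $T$ by requiring $\langle\vartheta,T\vartheta\rangle$ to be the mean of $\phi\|\vartheta\|^2$ on $V/N\Gamma$. It commutes with the $U_x$ for $x\in\Gamma$, because $\phi$ is $\Gamma$-periodic.

The measure $\|\theta_N\|^2dz$ on $V/N\Gamma$ has mass $\theta_N(0)$, which tends to $1$. Its density tends locally uniformly to $e^{-\pi|z|^2}$, whose integral over $V$ is $1$. As $\phi$ is bounded,
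$$\nu\langle\theta_N,T\theta_N\rangle=\int_{V/N\Gamma}\phi\,\|\theta_N\|^2dz\longrightarrow\int_V\phi(z)e^{-\pi|z|^2}dz\le\eps^{-g}.$$

Let $(\vartheta_i)$ be an orthonormal basis of eigenvectors of $T$. By Jensen's inequality, as in the Berezin--Lieb inequality, $\frac1\nu\log\det T$ is at least the mean of $(\log\phi)\cdot\frac1\nu\sum\|\vartheta_i\|^2$. The probability density $\frac1\nu\sum\|\vartheta_i\|^2$ does not depend on the orthonormal basis, so it is invariant under $N^{-1}\Omega$. Since $\log\phi$ is uniformly continuous, this mean tends to the mean of $\log\phi$. Finally, the mean square distance to a lattice is at least one third of the square of its covering radius \cite[lemme 2.2]{Au}. The second bound now follows from \eqref{amgm}.
\end{proof}

\subsection{Conclusion}\label{concl}
Let $N$ tend to infinity in \eqref{lower}. The average of the $D_\sigma$ is then at least $-h^+(A)-\frac12\log\chi(A,L)$. Together with Lemma~\ref{upper}, this proves Proposition~\ref{core}, and hence Theorem~\ref{key}.

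\subsection{Proofs of Theorems~\ref{mat}, \ref{per}, \ref{mw} and \ref{dia}}
For $\eps=1-3/\pi$ we have $6/(\pi(1-\eps))=2$ and $\frac12\log\frac1\eps<2$. With this value, \eqref{key1} gives Theorem~\ref{mat}, and the second assertion of Theorem~\ref{per} gives the first.

To prove that second assertion, extend $k$ as before and put $q=\chi(A)^{1/g}$. Choose $B\ne A$ of maximal dimension such that $\chi(B)\le q^{\dim B}$; this is possible since $B=0$ qualifies. Every $C\supsetneq B$, including $C=A$, satisfies $\chi(C)\ge q^{\dim C}$. Hence $\chi(C/B)\ge q^{\dim C/B}$ and
$$\beta(A/B,L)\le\frac{f(g)^{1/g}}q=\frac g{(\deg_LA)^{1/g}}.$$
Now apply \eqref{key1} to $A/B$, and use \eqref{hsub} and $\rho((A/B)_\sigma,L_\sigma)\le\delta(A_\sigma,L_\sigma)$.

For Theorem~\ref{mw}, note that $\omega$ lies in the tangent space of no proper abelian subvariety of $A_\omega$. So the essential minimum of $A_\omega$, at a suitable embedding of $k'$ above $\sigma_0$, is at most $\|\omega\|_{L,\sigma_0}$. Apply Theorem~\ref{per} to $A_\omega$ over $k'$, keep only this embedding, and use \eqref{hsub}.

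For Theorem~\ref{dia}, apply \eqref{key2} to $(\widehat A,L^\vee)$ with $\eps=e^{-3}$. By \S\ref{quot}, $\beta(\widehat A,L^\vee)$ is at most $e$ times the maximum in the statement. Moreover $3e/(\pi(1-e^{-3}))<3$.

\begin{rema} In \cite[\S4]{GR1} there is a finer statement involving $x=\min_{B\ne A}(\deg_LB/\deg_LA)^{1/\codim B}$. It improves in the same way. Fix $B\ne A$ defined over $k$, and put $\xi=x^{\codim B}\deg_LA/\deg_LB\le1$. For $C\supsetneq B$ and $t=\dim C/B$, the definition of $x$ gives $\deg_LC/\deg_LB\ge\xi x^{-t}$. Hence $\chi(C/B)\ge(\xi/(gx))^t$ and $\beta(A/B,L)\le egx/\xi$. Therefore
$$\moy\frac\xi{\delta(A_\sigma,L_\sigma,B_\sigma)^2}\le2eg\,x\,(h_F(A)+2g+2).$$
We do not treat subvarieties chosen independently at each place, as \cite[th\'eor\`eme 4.5]{GR1} allows.
\end{rema}

\section{Optimality}

The upper bound in Theorem~\ref{opt} follows from Theorem~\ref{per}. It remains to give examples.

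\subsection{Elliptic curves}
Let $E/\Q$ have integral modular invariant $j$, and give it its principal polarization. Put $y=\rho^{-2}=\delta^{-2}\ge\sqrt3/2$. Then
$$h_F(E)=\frac\pi6y-\frac12\log y+O(1)$$
(see \cite[remarque 1.2]{Au}), and $y\to\infty$ as $|j|\to\infty$. Hence $c_1=6/\pi$.

Now give $E^g$ the product polarization. The maximum in Theorem~\ref{dia} equals $1$, the squared diameter is at least $gy/4$, and $h_F(E^g)+5g=O(gy)$ with an absolute constant. So that theorem is sharp up to an absolute factor.

\subsection{Simple Jacobians}
Fix $g\ge2$ and put $n=2g+1$. Implied constants below depend only on $g$. For a large positive integer $a$, let $J_a/\Q$ be the principally polarized Jacobian of the curve
$$y^2+(ax-1)y=x^n.$$
The finite branch points are the roots of $P_a(x)=4x^n+(ax-1)^2$. This is a polynomial of Mignotte's type, with two very close roots. Put $R=a^{2/(n-2)}$.

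\emph{Simplicity.} We have $P_a(-u^2)=Q_a(u)Q_a(-u)$ with $Q_a(u)=2u^n-au^2-1$. The rational function $(2u^n-1)/u^2$ has $n$ critical points other than its poles, given by $u^n=-1/(n-2)$. They are simple, and their critical values are distinct because $n$ is odd. Its monodromy group is thus transitive and generated by transpositions, so it is $\mathfrak S_n$. By Hilbert's irreducibility theorem, $Q_a$ has Galois group $\mathfrak S_n$ over $\Q$ for infinitely many $a$. We keep only these $a$.

The polynomials $Q_a(u)$ and $Q_a(-u)$ are coprime, so $u\mapsto-u^2$ is a bijection from the roots of $Q_a$ to those of $P_a$. Hence $P_a$ is separable with Galois group $\mathfrak S_n$. Since $n\ge5$, Zarhin's theorem \cite{Za} shows that the geometric endomorphism ring of $J_a$ is $\Z$. In particular $\delta=\rho$ for $J_a$.

\emph{The height.} The open subset $2y+ax-1\ne0$ of the affine model over $\Z$ is \'etale over the $x$-line and meets every fibre. The Abel--Jacobi map based at infinity extends from it to the N\'eron model of $J_a$. So the N\'eron differentials are integral combinations of the forms $x^idx/(2y+ax-1)$, for $0\le i<g$. The stable height is at most the height of the N\'eron model, and therefore
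$$h_F(J_a)\le-\frac12\log\det\Big(\int_\C\frac{x^i\overline x^{\,l}}{|P_a(x)|}\,|dx\wedge d\overline x|\Big)_{0\le i,l<g}+O(1).$$
On the annulus $R\le|x|\le2R$ we have $P_a(x)=O(R^n)$, and the monomials are orthogonal there for Lebesgue measure. So this Hermitian matrix dominates a constant multiple of the diagonal matrix with entries $R^{2i+2-n}$, whose determinant is $R^{-g^2}$. Thus
\begin{equation}\label{exh}h_F(J_a)\le\frac{g^2}2\log R+O(1).\end{equation}

\emph{A short period.} Put $r_1=3a^{-1-n/2}$ and $r_2=R/5$. For large $a$, we have $|ax-1|^2>4|x|^n$ on both circles $|x-1/a|=r_i$. By Rouch\'e's theorem, each of them encloses exactly two roots of $P_a$. The annulus between them therefore lifts to two disjoint annuli on the curve, exchanged by the hyperelliptic involution. The core of either one is a standard non-separating cycle around two branch points, and it defines a period $\omega\ne0$.

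Let $\eta$ be a holomorphic form whose integral along this cycle is $\Pi$. Laurent expansion on the two annuli gives
$$\frac i2\int\eta\wedge\overline\eta\ge\frac{|\Pi|^2}\pi\log\frac{r_2}{r_1}.$$
The Riemann norm is dual to the norm whose square is the left-hand side. Hence
$$\rho^{-2}\ge\|\omega\|^{-2}\ge\frac1\pi\log\frac{r_2}{r_1}=\frac{n^2}{4\pi}\log R+O(1).$$
The degree of $J_a$ is $g!$. Comparing with \eqref{exh} as $a\to\infty$, we obtain
$$c_g\ge\frac{n^2}{2\pi g^2}\,(g!)^{1/g}\ge\frac{2g}{\pi e}.$$
This completes the proof of Theorem~\ref{opt}.

\section{Minimal degrees of elliptic isogenies}

We prove Theorem~\ref{iso}. We use the abelian surface of \cite[\S7]{GR1}. Since no logarithm of the degree remains, we are free to optimize its polarization by a limiting process.

Put $D=[k:\Q]$ and let $\psi\colon E_2\to E_1$ be an isogeny of degree $\Delta$. It generates $\Hom(E_2,E_1)\simeq\Z$. So it is cyclic, its conjugates over $k$ are among $\pm\psi$, and it is defined over an extension $k'/k$ of degree at most $2$. Fix an embedding $\sigma$ of $k'$. By cyclicity, the period lattice of $(E_1)_\sigma$ has a basis $(\omega_1,\omega_2)$ such that $\omega_2=\mathrm d\psi(\omega_2')$ for a period $\omega_2'$ of $(E_2)_\sigma$. Let $H_1$ be the principal Riemann form of $(E_1)_\sigma$. The matrix $G=(\operatorname{Re}H_1(\omega_i,\omega_l))$ has determinant $1$.

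A positive definite symmetric matrix $Q\in\mathrm M_2(\Q)$ defines a rational polarization of $E_1^2$, with squared norm $\sum Q_{il}H_1(z_i,z_l)$ and degree $2\det Q$. Let $L$ be its pull-back to $A=E_1\times E_2$ by $\mathrm{id}\times\psi$. Then $\deg_LA=2\Delta\det Q$.

As $E_1$ has no complex multiplication, the tangent line of an elliptic curve in $E_1^2$ has an equation with integer coefficients. It cannot contain $(\omega_1,\omega_2)$. Thus the period $(\omega_1,\omega_2')$ is tangent to no proper abelian subvariety of $A_\sigma$, and
$$\delta(A_\sigma,L_\sigma)^2\le\tr(QG).$$
The same bound holds at every embedding of $k'$ extending $\sigma|_k$, because replacing $\psi$ by $-\psi$ gives an isomorphic polarized surface. Theorem~\ref{per}, applied over $k'$ to an integral multiple of $L$, yields
$$\frac{\sqrt{2\Delta\det Q}}{D\tr(QG)}\le4\,(h_F(E_1)+h_F(E_2)+6).$$
Letting $Q$ tend to $G^{-1}$, we get
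$$\sqrt\Delta\le4\sqrt2\,D\,(h_F(E_1)+h_F(E_2)+6),$$
which is the first bound.

For the second, use $h_F(E_2)\le h_F(E_1)+\log\sqrt\Delta$ and
$$\log\sqrt\Delta\le\frac{\sqrt\Delta}{100D}+\log(100D)-1\le\frac{\sqrt\Delta}{100D}+\log D+4.$$
These give
$$(1-0.04\sqrt2)\sqrt\Delta\le8\sqrt2\,D\Big(h_F(E_1)+\frac12\log D+5\Big).$$
Since $8\sqrt2/(1-0.04\sqrt2)<12$, the theorem follows.

\end{document}
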